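\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{defn}[thm]{Definition}
\newtheorem{notation}[thm]{Notation}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\ch}{{\rm ch}_2}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Spec}{{\rm Spec}\,}
\numberwithin{equation}{section}

\begin{document}
\title{The error term for Hilbert-Kunz multiplicities under reduction mod $p$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

The subject of this paper is the rate at which the Hilbert-Kunz (HK) multiplicities of the reductions of a two dimensional ring converge as the characteristic grows.

Let $k$ be an algebraically closed field of characteristic $0$. Let $R$ be a two dimensional local ring of a closed point on a $k$-scheme of finite type, and let $I\subseteq R$ be an ideal of finite colength. Choose a spread of $(R,I)$, that is, a model over a finitely generated subring $A\subset k$. For a closed point $s\in\Spec A$, write $(R_s,I_s)$ for the geometric fibre, localized at the marked point, and $p$ for its characteristic. A statement holds \emph{for general $s$} if it holds at all closed points of a dense open subset. For $A=\Z$ this means all but finitely many primes.

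For a homogeneous ideal in a standard graded domain, Trivedi \cite{T2} proved that $HK(R_s,I_s)$ tends to a limit $HK(R,I)$, which is also a lower bound. Her proof uses the description of HK multiplicity by Harder-Narasimhan (HN) filtrations \cite{B1,T1}, and bounds the error by a multiple of $1/p$. Brenner, Li and Miller \cite{BLM} obtained the same limit from a single Frobenius power.

More is known for the maximal ideal of the cone over a smooth plane curve of degree $d$. There the error is $l^2/4dp^{2e}$, with $e\geq1$ and $0\le l\le d(d-3)$ \cite{T1}. In an example of Monsky, reproduced in \cite{T2}, it is $1/4p^2$, $1/4p^4$ or $0$, according to the class of $p$ modulo $9$. One is led to ask for the true order of the error in general, for the best constant, and for the singularities on which there is no error.

We answer these questions without assuming a grading. Suppose that $R$ is normal and that $I$ has $n$ generators. Let $\vol(R)$ be Wahl's volume of the singularity \cite{W1}. We prove (Theorem~\ref{main}) that there is a rational number $HK(R,I)$ such that, for general $s$,
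\begin{equation}\label{bound}
0\ \le\ HK(R_s,I_s)-HK(R,I)\ \le\ \binom n3\frac{\vol(R)}{4p^2}.
\end{equation}
In fact there is a complete expansion
$$HK(R_s,I_s)=HK(R,I)+\frac{b_1(s)}{p^2}+\frac{b_2(s)}{p^4}+\cdots,$$
whose coefficients all lie in one finite set of nonnegative rational numbers, independent of $s$. Normality is removed in Corollary~\ref{all}. In Trivedi's setting, for a curve of degree $d$ and geometric genus $g\ge1$, the bound is $\binom n3(g-1)^2/dp^2$.

The estimate is optimal in two senses.
\begin{enumerate}
\item The error vanishes for every ideal if $R$ is log canonical. Over an uncountable field, every other normal surface singularity has an ideal whose error is of exact order $p^{-2}$ on a dense set of $s$ (Theorem~\ref{lc}).
\item For each $n\geq3$ there is a pair $(R,I)$ over $\Q$ for which the upper bound in (\ref{bound}) is positive, and is attained at all large primes $p\equiv\pm3 \pmod 8$ (Theorem~\ref{sharp}).
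\end{enumerate}
In higher dimensions even the existence of the limit is an open question in general (see \cite{CR}), and we do not settle it.

The method is as follows. On an orbifold resolution of $R$ we extend each Frobenius pull back of the syzygy bundle of $I$ so that its second Chern character is maximal. One orbifold resolution serves for all these bundles, and the extensions are semistable of degree $0$ on every exceptional curve (Proposition~\ref{exist}). Their Chern characters compute the HK multiplicity (Proposition~\ref{formula}). The gain in Chern character caused by Frobenius is controlled by HN polygons on the exceptional curves (Corollary~\ref{energy}), and these polygons are bounded in Lemma~\ref{polygon}.

Optimizing a Chern class over extensions and covers is the idea behind the local Chern classes of Wahl \cite{W2} and Langer \cite{L1,L2}. Improving an extension by elementary modifications goes back to Langton \cite{Ln}, and was applied to a single exceptional divisor by Chen and Sun \cite{CS}. The estimate on curves starts from an argument of Shepherd-Barron \cite{SB}.

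\section{The HN polygon of $F^{e*}W$}

By a \emph{stacky curve} we mean a smooth, connected, proper, tame Deligne-Mumford stack of dimension one over an algebraically closed field. Its generic stabilizer may be nontrivial. The degrees of vector bundles on it are rational numbers with bounded denominators. Semistability and HN filtrations are defined as usual. In characteristic $p$, the absolute Frobenius is denoted by $F$.

\begin{lemma}\label{descent}
Let $\varphi:\Gamma\to C$ be a generically \'etale map from a smooth projective curve to a stacky curve. If $W$ is semistable on $C$, then $\varphi^*W$ is semistable.
\end{lemma}

\begin{proof}
On ordinary curves, HN filtrations commute with separable pull back. Hence the two pull backs of the HN filtration of $\varphi^*W$ to the normalization of $\Gamma\times_C\Gamma$ agree. The filtration therefore descends over the open set where $\varphi$ is \'etale. Saturating, we obtain a filtration of $W$ which pulls back to it. As $W$ is semistable, this filtration is trivial.
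\end{proof}

For $e=1$ and an ordinary curve, the next lemma is the oper bound of Joshi and Pauly \cite{JP}. For the extreme slopes of iterated pull backs, compare \cite{Zh}.

\begin{lemma}\label{polygon}
Let $C$ be a stacky curve in characteristic $p$, and let $\kappa\ge\max(0,\deg\Omega_C)$. Let $W$ be semistable of rank $r$ and slope $\mu$. Then, for $e\geq0$, every subbundle of rank $\rho$ of $F^{e*}W$ has degree at most
$$p^e\rho\mu+p^{e-1}\kappa\,\frac{\rho(r-\rho)}2 .$$
\end{lemma}

\begin{proof}
Let the HN filtration $(W_i)$ of $F^*W$ have quotients $Q_i$, of ranks $r_i$ and slopes $\mu_1>\mu_2>\cdots$. We first recall from \cite{SB} why
\begin{equation}\label{gap}
\mu_i-\mu_{i+1}\le\kappa .
\end{equation}
The canonical connection of $F^*W$ induces a linear map $W_i\to(F^*W/W_i)\otimes\Omega_C$. If it were zero, Cartier descent, which is \'etale local, would give a destabilizing subbundle of $W$. So it is nonzero, and comparison of slopes gives (\ref{gap}).

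We now use induction on $e$, the case $e=0$ being clear. For each $i$, form the decreasing arithmetic progression with $r_i$ terms, step $\kappa$ and mean $\mu_i$. Its first $\rho_i$ terms have sum $\rho_i\mu_i+\kappa\rho_i(r_i-\rho_i)/2$. Let $x_1\ge\cdots\ge x_r$ be the terms of all these progressions together.

A subbundle $\Phi\subseteq F^{e*}W$ of rank $\rho$ induces subsheaves of the bundles $F^{(e-1)*}Q_i$, of ranks $\rho_i$ with sum $\rho$. By the induction hypothesis and the inequality $p^{e-2}\le p^{e-1}$,
$$\deg\Phi\le p^{e-1}\sum_i\Big(\rho_i\mu_i+\kappa\frac{\rho_i(r_i-\rho_i)}2\Big)\le p^{e-1}(x_1+\cdots+x_\rho).$$

We claim that $x_l-x_{l+1}\le\kappa$ for all $l$. Otherwise each progression, together with its mean, would lie on one side of the interval $(x_{l+1},x_l)$. Two consecutive means would then lie on opposite sides, contrary to (\ref{gap}).

Put $y_l=p\mu+\kappa(\frac{r+1}2-l)$. By the claim, the sequence $x_l-y_l$ is nondecreasing. Its sum is zero, so its partial sums are nonpositive. Thus
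$$x_1+\cdots+x_\rho\le y_1+\cdots+y_\rho=p\rho\mu+\kappa\rho(r-\rho)/2,$$
as required.
\end{proof}

\section{The second Chern character of a lattice}

In this section the ground field is algebraically closed, of any characteristic. A \emph{surface} is a smooth, connected, proper, tame Deligne-Mumford stack of dimension two, with trivial generic stabilizer and projective coarse space. Intersection numbers and Chern numbers are rational \cite{V}.

Let $E=\sum E_i$ be a simple normal crossing divisor on a surface $Z$, with negative definite intersection matrix. It may be empty. Let $V$ be a vector bundle of rank $r$, given on the complement of $E$ and finitely many points.

\begin{defn}
A \emph{lattice} in $V$ is an extension of $V$ to a vector bundle on $Z$. A lattice is \emph{balanced} if its restriction to every $E_i$ is semistable of degree $0$.
\end{defn}

Reflexive sheaves on $Z$ are locally free. So lattices exist, and inclusions between them can be tested at the generic points of $E$.

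For a lattice $G$ and a subbundle $\Phi\subseteq G|_{E_i}$ of rank $\rho$, let $G^\Phi$ be the preimage of $\Phi(E_i)$ in $G(E_i)$. It is a lattice, and $G^\Phi/G=\Phi(E_i)$. Riemann-Roch for the embedding of $E_i$ gives
\begin{equation}\label{elem}
\ch(G^\Phi)-\ch(G)=\deg\Phi+\tfrac12\rho E_i^2 .
\end{equation}

\begin{notation}
Let $G\subseteq H$ be lattices, and let $t_i$ be a local equation of $E_i$. For $a\ge1$, let $\Phi_{ia}\subseteq G|_{E_i}$ be the subbundle which is generically the image of $t_i^aH\cap G$. Let $\rho_{ia}$ be its rank. Thus, if $G$ and $H$ have bases $(v_l)$ and $(t_i^{-a_l}v_l)$ at the generic point of $E_i$, then $\Phi_{ia}$ is spanned there by the $v_l$ with $a_l\ge a$.

We call the pair $(G,H)$ \emph{diagonal} if, \'etale locally on $Z$, a basis of $H$ is obtained by multiplying the vectors of a basis of $G$ by Laurent monomials in the $t_i$.
\end{notation}

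\begin{lemma}\label{compare}
With this notation,
$$\ch(H)-\ch(G)\le\sum_{i,a}\deg\Phi_{ia}+\frac12\sum_{i,a}\sum_{j,b}\min(\rho_{ia},\rho_{jb})\,E_i\cdot E_j .$$
For a diagonal pair, equality holds once each term of the double sum with $i\ne j$ is replaced by
$$\sum_{y\in E_i\cap E_j}\deg(y)\dim\big(\Phi_{ia}(y)\cap\Phi_{jb}(y)\big).$$
\end{lemma}

\begin{proof}
We use induction on $\sum\rho_{ia}$. If this sum is zero, then $G=H$. Otherwise choose $i$ with $\Phi=\Phi_{i1}\neq0$, and put $G'=G^\Phi$. Then $G'\subseteq H$. Let $\Phi'_{jb}$ be the subbundles attached to $(G',H)$.

The inclusion $G'\subseteq G(E_i)$ induces maps $\Phi'_{ia}\to\Phi_{i,a+1}(E_i)$, which are generically isomorphisms. Hence
\begin{equation}\label{same}
\deg\Phi'_{ia}\le\deg\Phi_{i,a+1}+\rho_{i,a+1}E_i^2 .
\end{equation}
Note that $\rho_{i,a+1}=\min(\rho_{i1},\rho_{i,a+1})$.

For $j\ne i$, the bundle $\Phi'_{jb}$ is the saturation of $\Phi_{jb}$ in $G'|_{E_j}$. So $\Phi'_{jb}/\Phi_{jb}$ embeds in $(G'/G)|_{E_j}$. At each point of $E_i\cap E_j$, the latter sheaf is killed by the maximal ideal and has dimension $\rho_{i1}$. Also, $\Phi'_{jb}/\Phi_{jb}$ is locally generated by $\rho_{jb}$ elements. Hence
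\begin{equation}\label{other}
\deg\Phi'_{jb}\le\deg\Phi_{jb}+\min(\rho_{i1},\rho_{jb})\,E_i\cdot E_j .
\end{equation}

Add (\ref{elem}) to the inequality for $(G',H)$, and substitute (\ref{same}) and (\ref{other}). The new intersection terms are exactly the terms in the statement which involve the index $(i,1)$. This proves the inequality.

If $(G,H)$ is diagonal, then so is $(G',H)$, and all the subbundles are locally spanned by basis vectors. Then (\ref{same}) is an equality, and the length of $\Phi'_{jb}/\Phi_{jb}$ at $y$ is $\dim(\Phi_{i1}(y)\cap\Phi_{jb}(y))$. The dimensions of the other intersections are unchanged, apart from the shift of the index $a$. The same induction gives the equality.
\end{proof}

\begin{cor}\label{energy}
Let $G$ be a lattice, and let $M_1,\dots,M_r$ be $\Q$-divisors supported on $E$. Suppose that, for all $i$ and $\rho$, every subbundle of rank $\rho$ of $G|_{E_i}$ has degree at most $(M_1+\cdots+M_\rho)\cdot E_i$, with equality for $\rho=r$. Then every lattice $H$ in $V$ satisfies
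$$\ch(H)\le\ch(G)-\frac12\sum_lM_l^2 .$$
\end{cor}

\begin{proof}
Let $T$ be a divisor supported on $E$. Replacing $G$ by $G(-T)$ and $M_l$ by $M_l-T$ preserves the hypothesis. It also preserves the right side, because $c_1(G)\cdot T=\sum M_l\cdot T$. So we may assume $G\subseteq H$.

Put $T_l=\sum_i\#\{a:\rho_{ia}\ge l\}\,E_i$. Lemma~\ref{compare} and the hypothesis give
$$\ch(H)-\ch(G)\le\sum_l\big(M_l\cdot T_l+\tfrac12T_l^2\big).$$
Now use $(M_l+T_l)^2\le0$.
\end{proof}

\begin{notation}\label{root}
Assume now that $Z$ has only finitely many stacky points, and that none of them is a node of $E$. Let $m$ be the least common multiple of the orders of their stabilizers.

For $N$ invertible in the ground field, let $\pi:Z_N\to Z$ be the stack obtained by extracting an $N$-th root of each $E_i$ \cite{Ca}. It is a surface, with a simple normal crossing divisor $E_N=\sum E_{i,N}$, and
\begin{equation}\label{crepant}
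\pi^*E_i=NE_{i,N},\qquad K_{Z_N}+E_N=\pi^*(K_Z+E).
\end{equation}

Let $G$ be a lattice on $Z$, with complete flags $\Psi_{i1}\subset\cdots\subset\Psi_{ir}=G|_{E_i}$ of subbundles. Let $\Pi$ be the polytope of weights $w=(w_{il})$ with
$$1\ge w_{i1}\ge\cdots\ge w_{ir}\ge0\quad\text{for all }i.$$
If $w\in\Pi$ has coordinates in $\frac1N\Z$, define a lattice $G(w)$ on $Z_N$ as follows. At the generic point of $E_i$, choose a basis $(v_l)$ of $G$ adapted to the flag, and take $(t_i^{-w_{il}}v_l)$ as a basis of $G(w)$. The result does not depend on this choice.
\end{notation}

The following lemma is the familiar description of parabolic bundles and their Chern characters; compare \cite{IS}.

\begin{lemma}\label{parabolic}
Every lattice on $Z_N$ has the form $G(w)$. Moreover
$$\ch(G(w))=\ch(G)+\sum_{i,l}w_{il}\deg(\Psi_{il}/\Psi_{i,l-1})+Q(w),$$
where
$$Q(w)=\frac12\sum_{i,l}w_{il}^2E_i^2+\sum_{i<j}\ \sum_{y\in E_i\cap E_j}\ \sum_lw_{il}\,w_{j,\sigma_y(l)},$$
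and the permutation $\sigma_y$ is the relative position of the two flags at $y$.
\end{lemma}

\begin{proof}
Let $H$ be a lattice on $Z_N$. Over the generic point of $E_i$ it is a $\Z/N$-graded free module over $\sO[t_i^{1/N}]$. So it has a homogeneous basis $(t_i^{-w_{il}}v_l)$, where the $v_l$ are rational sections of $V$ and $1>w_{i1}\ge\cdots\ge w_{ir}\ge0$. The $v_l$ define a lattice $G$ on $Z$ and, by saturation, flags on the $E_i$. Then $H=G(w)$.

At a node $y$, choose a basis of the fibre of $G$ adapted to both flags. Extend each vector along each of the two branches, inside the appropriate member of the flag, and then lift it to a local section of $G$. Away from the nodes there is only one flag to consider. This shows that $(\pi^*G,G(w))$ is diagonal.

Its subbundle $\Phi_{ia}$ is the pull back of $\Psi_{il}$, where $l$ is the number of weights on $E_i$ that are at least $a/N$. Pull back to $E_{i,N}$ divides degrees by $N$. Also $E_{i,N}^2=E_i^2/N^2$, and each node of $E_N$ has degree $1/N^2$. The equality in Lemma~\ref{compare} now gives the formula.
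\end{proof}

\begin{proposition}\label{exist}
There is an integer $N_0$, depending only on $r$, $m$ and the numbers $E_i\cdot E_j$, with the following property. Let $N$ be a multiple of $N_0$ which is invertible in the ground field. Then every $V$ of rank $r$ has a balanced lattice on $Z_N$. A lattice on $Z_N$ is balanced if and only if it maximizes $\ch$ among the lattices in $V$ on $Z_N$.
\end{proposition}

\begin{proof}
Only finitely many forms $Q$ occur in Lemma~\ref{parabolic}. They are negative definite, since the Cauchy-Schwarz inequality gives
$$Q(w)\le\tfrac12\Big(\sum_i\|w_i\|E_i\Big)^2,\qquad \|w_i\|^2=\sum_lw_{il}^2 .$$
The linear coefficients in that lemma lie in $\frac1m\Z$.

The polynomial $\ch(G(w))$ has a unique maximum point on $\Pi$. This point is its unique critical point on the affine span of some face. For a fixed form and a fixed face, that critical point is an affine function of the linear coefficients, defined over $\Q$. Hence there is an integer $N_0$, depending only on the stated data, such that the maximum point always has coordinates in $\frac1{N_0}\Z$.

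On $Z_N$ the values of $\ch$ on lattices are bounded above, by Corollary~\ref{energy}. They have bounded denominators, by (\ref{elem}). So a maximizer $H$ exists.

Let $u$ be a positive integer invertible in the ground field. By Lemma~\ref{parabolic} and the choice of $N_0$, every lattice on $Z_{Nu}$ has $\ch$ at most that of some lattice on $Z_N$. Thus the pull back of $H$ to $Z_{Nu}$ is still a maximizer. Modify it along the pull back of a subbundle $\Phi\subseteq H|_{E_{i,N}}$ of rank $\rho$, or twist it by $-E_{i,Nu}$. We obtain
$$\frac{\deg\Phi}{u}+\frac{\rho E_{i,N}^2}{2u^2}\le0,\qquad
-\frac{\deg H|_{E_{i,N}}}{u}+\frac{rE_{i,N}^2}{2u^2}\le0 .$$
Letting $u\to\infty$ shows that $H$ is balanced.

Conversely, a balanced lattice is a maximizer, by Corollary~\ref{energy} with all $M_l=0$.
\end{proof}

\section{Applications}

\begin{notation}\label{setup}
Let $R=\sO_{X,x}$, where $X$ is a normal projective surface over an algebraically closed field, smooth away from the closed point $x$. Let $I=(f_1,\dots,f_n)\subseteq R$ have finite colength, and put $r=n-1$. Fix a vector bundle $V$ on $X\setminus\{x\}$ which, near $x$, is the kernel of $(f_1,\dots,f_n):\sO^n\to\sO$.

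Let $Y$ be a smooth projective surface in the ordinary sense, with a generically finite surjection $Y\to X$ of degree $\delta$. Assume that the reduced preimage of $x$ is a simple normal crossing divisor $C=\sum C_j$, and that $I\sO_Y=\sO_Y(-D)$ with $D$ supported on $C$. The divisor $C$ is negative definite. Let $S$ be the lattice in the pull back of $V$ which, near $C$, is the kernel of $\sO^n\to\sO(-D)$.
\end{notation}

\begin{proposition}\label{formula}
Suppose that the characteristic is $p>0$. For each $e\geq 0$, let $G_e$ be a balanced lattice on $Y$ in the pull back of $F^{e*}V$. Then
$$\delta\, HK(R,I)=-\frac{D^2}2-\ch(S)+\lim_{e\to\infty}\frac{\ch(G_e)}{p^{2e}} .$$
\end{proposition}

\begin{proof}
Put $Y_R=Y\times_X\Spec R$. In this proof $H^0$ and $H^1$ are taken on $Y_R$, where $H^2$ vanishes, and $h^1$ denotes the length of $H^1$. The ring $R'=H^0(\sO)$ is normal, and finite of rank $\delta$ over $R$. So, by \cite{M},
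$$\ell(R'/I^{[q]}R')=\delta\,HK(R,I)\,q^2+O(q),\qquad q=p^e.$$

On $Y_R$ we have the exact sequence
$$0\to F^{e*}S\to\sO^n\to\sO(-qD)\to0 .$$
It shows that $I^{[q]}R'$ has colength $h^1(F^{e*}S)+O(1)$ in $H^0(\sO(-qD))$. It also shows that $h^1(\sO(-qD))=O(1)$, so that $H^0(\sO(-qD))$ has colength $\chi(\sO_{qD})+O(1)$ in $R'$. Therefore
\begin{equation}\label{length}
\ell(R'/I^{[q]}R')=-\tfrac12q^2D^2+h^1(F^{e*}S)+O(q).
\end{equation}

\noindent{\bf Claim}. We have $H^0(G_e)=H^0(F^{e*}S)$ and $h^1(G_e)=O(1)$.

Every nonzero effective divisor $T$ supported on $C$ has a component $C_j$ with $T\cdot C_j<0$. Then $G_e(T)|_{C_j}$ is semistable of negative degree, so $H^0(G_e(T))=H^0(G_e(T-C_j))$. By induction on $T$, every section of $G_e$ over $Y_R\setminus C$ extends to $Y_R$. The same holds for $F^{e*}S$, by the exact sequence and the normality of $R'$. This gives the first assertion.

Fix an effective divisor $T_0$, supported on $C$, with $-T_0\cdot C_j>K_Y\cdot C_j$ for all $j$. For $T$ and $C_j$ as above, consider
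$$0\to G_e(-T_0-T+C_j)|_{C_j}\to G_e(-T_0)|_T\to G_e(-T_0)|_{T-C_j}\to0 .$$
The first term is semistable of slope greater than $\deg\Omega_{C_j}$, so its $H^1$ vanishes. By induction on $T$ and the theorem on formal functions, $H^1(G_e(-T_0))=0$. Thus $h^1(G_e)=h^1(G_e|_{T_0})$. This is bounded, since $G_e|_{T_0}$ is filtered by semistable bundles on the $C_j$ whose number, ranks and slopes do not depend on $e$. The claim follows.

Comparing $G_e$ and $F^{e*}S$ with a common sublattice, and using the claim, we get
$$\chi(Y,G_e)-\chi(Y,F^{e*}S)=h^1(F^{e*}S)-h^1(G_e)=h^1(F^{e*}S)+O(1).$$
The determinants of $G_e$ and $F^{e*}G_0$ differ by a divisor supported on $C$ and orthogonal to every $C_j$. Hence $c_1(G_e)=q\,c_1(G_0)$. By Riemann-Roch, the left side above is $\ch(G_e)-q^2\ch(S)+O(q)$. Substitute this in (\ref{length}) and divide by $q^2$.
\end{proof}

\begin{notation}\label{volume}
Now let the ground field be $k$, of characteristic $0$. Take a log resolution of $X$, with reduced exceptional divisor as boundary, and run the log minimal model program over $X$ \cite{KM}. The result is a dlt pair whose log canonical divisor is nef over $X$. Its singular points are quotient singularities, and the pair is plt at each of them.

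Let $Z$ be the associated smooth stack \cite{V}, with boundary $E$. Then $(Z,E)$ satisfies the assumptions of Notation~\ref{root}. Let $P$ be the $\Q$-divisor supported on $E$ with
$$P\cdot E_i=(K_Z+E)\cdot E_i\ \ge 0\quad\text{for all }i .$$
On the log resolution, $P$ gives the nef part of the relative Zariski decomposition of the log canonical divisor. Wahl's volume is $\vol(R)=-P^2$. It vanishes if and only if $R$ is log canonical \cite{W1}.
\end{notation}

\begin{thm}\label{main}
Let $R$ be a normal two dimensional local ring over $k$, as above. Let $I$ be an ideal of finite colength generated by $n$ elements, and put
$$B=\binom n3\frac{\vol(R)}4 .$$
There are a rational number $HK(R,I)$ and a positive integer $\Delta$ such that, for any spread and for general $s$,
$$HK(R_s,I_s)=HK(R,I)+\sum_{e\ge1}\frac{b_e(s)}{p^{2e}},\qquad b_e(s)\in\frac1\Delta\Z\cap[0,B].$$
Moreover
\begin{equation}\label{tail}
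\sum_{e\ge\nu}\frac{b_e(s)}{p^{2e}}\le\frac B{p^{2\nu}}\qquad\text{for every }\nu\ge1 .
\end{equation}
In particular (\ref{bound}) holds.
\end{thm}

\begin{proof}
Choose any multiple $N$ of $N_0$, and any balanced lattice $G$ in $V$ on $Z_N$. The stack $Z_N$ has a finite surjective cover by a scheme \cite{V}. Resolving a component of this cover, we obtain $Y\to Z_N$ such that $Y\to X$ is as in Notation~\ref{setup}.

Each $C_j$ is either generically \'etale over some $E_{i,N}$, or maps to a point of $Z_N$. In the second case, a bundle pulled back from $Z_N$ becomes trivial on a finite \'etale cover of $C_j$. Together with Lemma~\ref{descent}, this shows that balanced lattices on $Z_N$ pull back to balanced lattices on $Y$.

We may enlarge $A$. Indeed, a dominant map of finite type has a dense open set in its image, and HK multiplicity is unchanged by extension of the ground field. So we may assume that all these data are defined over $A$, that $mN$ is invertible in $A$, and that the stated geometric properties and intersection numbers persist on the geometric fibres. By openness of semistability on the curves $C_j$, we may also assume that $G_s$ is balanced, since each $E_{i,N}$ is dominated by some $C_j$.

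Fix such an $s$, and put $G_0=G_s$. The integer $N_0$ is the same on the fibre. So, for $e\ge1$, Proposition~\ref{exist} provides a balanced lattice $G_e$ in $F^{e*}V_s$ on $(Z_N)_s$. Put $\gamma_e=\ch(G_e)$. Pulling back to $Y_s$ shows that $\gamma_e\in\frac1{2\delta}\Z$, and Proposition~\ref{formula} gives
$$HK(R_s,I_s)=\alpha+\lim_{e\to\infty}\frac{\gamma_e}{p^{2e}},\qquad
\alpha=-\frac1\delta\Big(\frac{D^2}2+\ch(S)\Big).$$
The rational numbers $\alpha$ and $\gamma_0$ do not depend on $s$. Define
$$HK(R,I)=\alpha+\gamma_0,\qquad \Delta=2\delta,\qquad b_e(s)=\gamma_e-p^2\gamma_{e-1}.$$
This gives the expansion. Since $b_e(s)=\ch(G_e)-\ch(F^*G_{e-1})$, Proposition~\ref{exist} shows that $b_e(s)\ge0$, and that
\begin{equation}\label{zero}
b_e(s)=0\quad\Longleftrightarrow\quad F^*G_{e-1}\text{ is balanced}.
\end{equation}

It remains to prove (\ref{tail}), which also implies $b_\nu(s)\le B$. We write $P$ also for its pull back to $(Z_N)_s$. By (\ref{crepant}) and adjunction,
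$$P\cdot E_{i,N}\ge\max(0,\deg\Omega_{E_{i,N}}).$$
For $e\ge\nu$, apply Lemma~\ref{polygon} to each restriction $G_{\nu-1}|_{E_{i,N}}$, with $\kappa=P\cdot E_{i,N}$. It shows that $F^{(e-\nu+1)*}G_{\nu-1}$ satisfies the hypothesis of Corollary~\ref{energy} with
$$M_l=p^{e-\nu}\Big(\frac{r+1}2-l\Big)P .$$
Since $r=n-1$,
$$-\frac12\sum_lM_l^2=p^{2(e-\nu)}\,\frac{r^3-r}{24}\,\vol(R)=p^{2(e-\nu)}B .$$
Taking $H=G_e$ in that corollary and dividing by $p^{2e}$, we find
$$\frac{\gamma_e}{p^{2e}}-\frac{\gamma_{\nu-1}}{p^{2(\nu-1)}}\le\frac B{p^{2\nu}} .$$
As $e\to\infty$, the left side tends to the sum in (\ref{tail}).
\end{proof}

\begin{remark}
If $b_\nu(s)$ is the first nonzero coefficient, the error lies between $1/(\Delta p^{2\nu})$ and $B/p^{2\nu}$. Also, the quantity $p^2\big(HK(R_s,I_s)-HK(R,I)\big)$ has only finitely many limit points as $p\to\infty$, and they are rational. These features of Monsky's example therefore hold in general.
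\end{remark}

For an arbitrary two dimensional $R$, let $R_1,\dots,R_t$ be the local rings at the maximal ideals of the normalizations of the two dimensional quotients $R/\mathfrak p$, for $\mathfrak p$ prime. Let $\ell_i$ be the length of $R_{\mathfrak p}$ for the corresponding $\mathfrak p$. Define $\vol(R)=\sum\ell_i\vol(R_i)$.

\begin{cor}\label{all}
With this definition, Theorem~\ref{main} holds without the assumption of normality. In particular, consider the vertex of a two dimensional standard graded domain whose curve has degree $d$ and geometric genus $g$. If $g\geq1$, then for general $s$
$$0\le HK(R_s,I_s)-HK(R,I)\le\binom n3\frac{(g-1)^2}{d\,p^2}.$$
If $g=0$, the difference vanishes for general $s$.
\end{cor}

\begin{proof}
Spread out the normalizations and a prime filtration of $R$. Additivity of HK multiplicity \cite{M} gives
$$HK(R_s,I_s)=\sum_i\ell_i\,HK((R_i)_s,(IR_i)_s)$$
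for general $s$. Now add the expansions for the $R_i$.

In the graded case the normalization is resolved by one smooth curve $E$ of genus $g$, with $E^2=-d$. If $g\ge1$, then $P=-(2g-2)E/d$, so $\vol(R)=(2g-2)^2/d$. If $g=0$, the normalization is a quotient singularity and $\vol(R)=0$.
\end{proof}

We next show that the order $p^{-2}$ occurs on every normal singularity of positive volume.

\begin{thm}\label{lc}
Let $R$ be normal.
\begin{enumerate}
\item If $R$ is log canonical, then for every $I$ we have $HK(R_s,I_s)=HK(R,I)$ for general $s$.
\item If $R$ is not log canonical and $k$ is uncountable, then there are an ideal $I$ and a constant $c>0$ such that
$$HK(R_s,I_s)-HK(R,I)\ge c/p^2$$
for a Zariski dense set of closed points $s$.
\end{enumerate}
\end{thm}

\begin{proof}
Part (1) is the case $B=0$ of Theorem~\ref{main}. In part (2), $E$ is connected and we may assume that $P\cdot E_1>0$. We shall construct a balanced lattice first, and an ideal afterwards.

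\smallskip
\noindent\emph{Step 1.} For large $N$, each $E_{i,N}$ has a finite \'etale cover $u_i:\Gamma_i\to E_{i,N}$ by an ordinary curve, with $\Gamma_1$ of genus at least $2$.

Let $E_i'$ be the orbifold curve obtained from $E_i$ by giving order $N$ to the nodes of $E$ on it. Then $E_{i,N}$ is the gerbe of $N$-th roots of $\sO(E_i)$ over $E'_i$. So it suffices to find an ordinary curve, finite \'etale over $E_i'$, on which $\sO(E_i)$ has degree divisible by $N$.

If $P\cdot E_i>0$, then $\deg\Omega_{E'_i}>0$ for large $N$. So $E'_i$ has a finite \'etale cover by a curve of genus at least $2$ \cite{F}. A further \'etale cover of degree $N$ has the required property.

If $P\cdot E_i=0$, then $E_i$ contains a node, since $E$ is connected. By adjunction $E_i$ is rational, and it has either two nodes and no stacky point, or one node and two points of order $2$. Then $E'_i$ is the quotient stack of $\mathbb P^1$ by a cyclic or dihedral group. The map $\mathbb P^1\to E_i$ factors through $z\mapsto z^N$, so $\mathbb P^1$ has the required property.

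\smallskip
\noindent\emph{Step 2.} There is a semistable bundle $W$ of rank $2$ and degree $0$ on $\Gamma_1$ such that $F^*W_s$ is not semistable for a dense set of $s$.

In large characteristic, every curve of the genus of $\Gamma_1$ has a semistable bundle of rank $2$ and degree $0$ which is destabilized by Frobenius \cite[\S1.1]{JP}. Spread out $\Gamma_1$ over $A$. The semistable bundles of rank $2$ and degree $0$ on its fibres are parametrized by an open part of a Quot scheme of finite type over $A$. Let $\Sigma$ be the set of closed points of this scheme whose bundles are destabilized by Frobenius.

Some irreducible component of the closure of $\Sigma$ dominates $\Spec A$. The points of $\Sigma$ are dense in that component. Since $k$ is uncountable, its function field embeds in $k$ over $A$. The resulting bundle $W$ has the stated property, which persists when the base ring is enlarged.

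\smallskip
\noindent\emph{Step 3.} We construct a bundle over the completion $\widehat R$.

Let $W_1$ be the sum of $W$ and a trivial bundle, and let $W_i$ be trivial on $\Gamma_i$ for $i\neq1$. Choose the ranks so that all the $u_{i*}W_i$ have the same rank. These bundles are semistable of degree $0$, since on a finite \'etale cover they become sums of pull backs of $W_i$.

The stabilizer of a node acts freely on the fibre of $u_i$. So the fibre of $u_{i*}W_i$ at a node is a multiple of the regular representation. Hence these bundles can be glued to a bundle on $E_N$.

The obstructions to extending it to the successive thickenings of $E_N$ lie in groups $H^2$ of coherent sheaves on $E_N$, which vanish. By the Grothendieck existence theorem for stacks \cite{O}, it extends to a bundle $\widehat G$ on $Z_N\times_X\Spec\widehat R$. Adding $(\det\widehat G)^{-1}$, we may assume that $\widehat G$ has trivial determinant.

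\smallskip
\noindent\emph{Step 4.} We construct the ideal.

The sections of $\widehat G$ on the punctured spectrum form a reflexive $\widehat R$-module $M$. Choose an embedding $M\subset\widehat R^n$ whose cokernel is nonzero and torsion free. By Bourbaki's theorem \cite[VII, \S4, no.~9]{Bo}, this cokernel has a free submodule $\widehat R^b$ whose quotient is isomorphic to an ideal $J$. Thus we have an exact sequence
$$0\to M\oplus\widehat R^b\to\widehat R^n\to J\to0 .$$
The divisor class of $J$ is trivial, so we may take $J$ to have finite colength. Then $J=I\widehat R$ for an ideal $I\subseteq R$ with $n$ generators.

Any two surjections $\widehat R^n\to J$ have isomorphic kernels. So $\widehat G\oplus\sO^b$ is a lattice in the completion of the bundle $V$ attached to $I$. It comes from a lattice $G$ on $Z_N$. Indeed, it lies between the completions of two lattices on $Z_N$, and their quotient is unchanged by completion.

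The lattice $G$ is balanced. By Lemma~\ref{descent}, applied to common covers of the exceptional curves, so is its pull back to $Z_{NN_0}$. Use this pull back in the proof of Theorem~\ref{main}. Since $W$ is a direct summand of $u_1^*G$, the criterion (\ref{zero}) gives $b_1(s)>0$ for all general $s$ in the dense set of Step 2. So we may take $c=1/\Delta$. In particular $I\ne R$.
\end{proof}

Finally we show that the constant in (\ref{bound}) cannot be lowered for any $n\geq3$. The case $n=3$ of the next theorem follows from the computations of Han and Monsky \cite{HM}. The construction of syzygies on a Fermat curve is the one used by Brenner in \cite{B2}.

\begin{thm}\label{sharp}
Let $R$ be the local ring at the vertex of $x^4+y^4+z^4=0$, so that $\vol(R)=4$. For every $n\ge3$ there is an ideal $I$, generated by $n$ forms with rational coefficients, such that
$$HK(R_p,I_p)-HK(R,I)=\binom n3\frac1{p^2}$$
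for all large primes $p\equiv\pm3\pmod8$.
\end{thm}

\begin{proof}
On the Fermat quartic curve, let $W$ be the kernel of $(x,y,z):\sO^3\to\sO(1)$. It has slope $-2$, and it is semistable in every odd characteristic. Indeed, a quotient line bundle of $W^\vee$ of degree less than $2$ is globally generated, hence trivial, whereas $H^0(W)=0$.

Write $p=4b\pm1$ with $b$ odd. In a polynomial ring in $u,v$, the syzygy module of $u^b,v^b,(u+v)^b$ is free on two generators whose total degrees add up to $3b$. So there is a nonzero syzygy of total degree $(3b-1)/2$. Setting $u=x^4$ and $v=y^4$ gives a syzygy of $x^{4b},y^{4b},z^{4b}$ of total degree $6b-2$.

If $p=4b-1$, this is already a relation among $x^p,y^p,z^p$. If $p=4b+1$, it becomes one after multiplication by $xyz$. In both cases its total degree is $(3p-1)/2$. So $F^*W$ contains $\sO(-(p-1)/2)$, of degree $-2p+2$. By Lemma~\ref{polygon} with $\kappa=4$, this subsheaf is saturated. The quotient has degree $-2p-2$.

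Put $r=n-1$ and $a=\binom r2$. The bundle ${\rm Sym}^{r-1}(W^\vee)$ is globally generated, of rank $r$ and determinant $\sO(a)$. As the base is a curve, $r+1$ general sections over $\Q$ generate it. Dualizing, we obtain
$$0\to V\to\sO^n\to\sO(a)\to0,\qquad V=({\rm Sym}^{r-1}(W^\vee))^\vee .$$
Let $I$ be generated by the $n$ forms of degree $a$ which define the surjection.

For large $p\equiv\pm3\pmod 8$, the filtration of $F^*W$ induces a filtration of $F^*V$ whose quotients are line bundles of degrees $p\lambda_l$, where
$$\lambda_l=-2(r-1)+\frac{2(r+1-2l)}p,\qquad l=1,\dots,r .$$
These degrees decrease, so this is a strongly semistable HN filtration. For generators of equal degree $a$ on a curve of degree $d$, the formula of \cite{B1,T1} reads
$$HK(R_p,I_p)=\frac{da^2}2+\frac1{2d}\sum_l\lambda_l^2 .$$
With $d=4$ this gives
$$HK(R_p,I_p)=2a^2+\frac{r(r-1)^2}2+\frac{r^3-r}{6p^2}.$$
Letting $p\to\infty$ identifies the constant term with $HK(R,I)$. The last term is $\binom n3/p^2$.
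\end{proof}

\begin{remark}
Theorem~\ref{lc}(1) does not extend to all dimensions. The cone $x_1^2+\cdots+x_5^2=0$ is a canonical singularity, but its HK multiplicity in odd characteristic is $(29p^2+15)/(24p^2+12)$ \cite{GM}. The error there is still of order $p^{-2}$. We do not know whether a bound of this order holds in higher dimensions whenever the limit exists.
\end{remark}

\end{document}
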